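\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\DD{\mathbb{D}}
\newcommand\G{\mathcal{G}}
\newcommand\eps{\varepsilon}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\diag}{diag}
\newcommand{\loc}{\mathrm{loc}}
\numberwithin{equation}{section}

\begin{document}

\title[DNLS below $L^2(\R)$]{The derivative nonlinear Schr\"odinger flow extends to $H^{-3/8}(\R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the data-to-solution map of the derivative nonlinear Schr\"odinger equation extends continuously from $\R\times H^s(\R)$ into the distributions if and only if $s\geq-\frac38$. The scaling-critical exponent is $s=0$. For the primitive of the solution, such an extension exists for every $s>-\frac12$, and we determine its optimal integrability.
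\end{abstract}

\maketitle

\section{Introduction}

We study the derivative nonlinear Schr\"odinger equation
\begin{equation}\tag{DNLS}\label{DNLS}
i\partial_tq+q''+i(|q|^2q)'=0
\end{equation}
for $q:\R\times\R\to\C$, where $'=\partial_x$. Each Schwartz function $q_0$ launches a unique global Schwartz solution \cite{HO,JLPS}, which we denote by $q(t)=\Phi(t,q_0)$. Harrop-Griffiths, Killip, Ntekoume, and Vi\c{s}an \cite{HKNV} proved that $\Phi$ has a jointly continuous extension $\R\times L^2\to L^2$.

The $L^2$ norm is invariant under the symmetry $q\mapsto R^{1/2}q(R^2t,Rx)$, so one might expect that rougher data do not determine a solution. We show that they do, and we find the exact threshold.

\begin{theorem}\label{t:main}
The map $\Phi$ extends to a jointly continuous map $\R\times H^s(\R)\to\mathcal D'(\R)$ if and only if $s\geq-\frac38$.
\end{theorem}

There is no restriction on the size of the data or on the length of time. One can go lower still by following the primitive
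\[
Q(t,x):=\int_0^xq(t,y)\,dy+\int_0^t\bigl[iq'-|q|^2q\bigr](\tau,0)\,d\tau,
\]
which solves the potential form $i\partial_tQ+Q''+i|Q'|^2Q'=0$ of the equation.

\begin{theorem}\label{t:p}
Let $0<p<\infty$ and $s_p:=-\frac{p+2}{4p+4}$. The map $(t,q_0)\mapsto Q(t)$ extends to a jointly continuous map $\R\times H^s(\R)\to L^p_\loc(\R)$ if and only if $s\geq s_p$. When $s>s_p$, the extension remains sequentially continuous if $H^s$ is given its weak topology.
\end{theorem}

Note that $s_2=-\frac13$, $s_1=-\frac38$, and $s_p\downarrow-\frac12$ as $p\downarrow0$. Thus all data in $H^s$ with $s>-\frac12$ are covered. The proof does not use the theorem of \cite{HKNV}, and recovers it in a stronger form.

\begin{corollary}\label{C:L2}
On $L^2(\R)$, the maps $\Phi(t,\cdot)$ form a group and preserve the norm. The map $\Phi:\R\times L^2\to L^2$ is jointly sequentially continuous both for the norm topology and for the weak topology.
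\end{corollary}

As in \cite{HKNV}, solutions are defined as limits of Schwartz solutions. For $s<0$ we do not claim that $|q|^2q$ is locally integrable. Nor do we claim well-posedness with values in $H^s$. That is false, because a loss of derivatives is unavoidable:

\begin{proposition}\label{P:loss}
Let $-\frac12<s<0$ and $\sigma>\frac s{1+2s}$. There are Schwartz solutions $q_N$ and times $t_N\to0$ with $\|q_N(0)\|_{H^s}\to0$ and $\|q_N(t_N)\|_{H^\sigma}\to\infty$.
\end{proposition}

For $-\frac38<s\leq-\frac13$, Theorem~\ref{t:p} and Sobolev embedding give continuity of $\Phi$ with values in $H^{s/(1+2s)}_\loc$, which matches this loss. We do not know whether the same holds for $-\frac13<s<0$.

\subsection{Prior work}
Takaoka \cite{Tak} proved local well-posedness in $H^{1/2}(\R)$. Global solutions of arbitrary mass were obtained in weighted spaces by Jenkins, Liu, Perry, and Sulem \cite{JLPS}, and in $H^{1/2}$ by Bahouri and Perelman \cite{BP}. The method of commuting flows, together with the equicontinuity theorem of \cite{HKV}, led first to $H^{1/6}$ in \cite{KNV,HKV} and then to $L^2$ in \cite{HKNV}. More recent papers treat large data on the circle \cite{BP2} and uniform local smoothing in $L^2(\R)$ \cite{Maj}.

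The results we know of for $H^s(\R)$ with $s<0$ are negative. Self-similar solutions \cite{FGO} are invoked in \cite{HKNV} as an obstruction to well-posedness, and Wang and Zine \cite{WZ} proved norm inflation for the gauged equation. Weak continuity in $L^2(\R)$ is known for the cubic Schr\"odinger equation \cite{GM}, for which that space is subcritical.

\subsection{Description of the method}
Kaup and Newell \cite{KN} showed that \eqref{DNLS} is the compatibility condition for
\begin{equation}\label{Lax}
\Psi'=U\Psi,\qquad \partial_t\Psi=\bigl[2\lambda U+i\lambda|q|^2\sigma_3+\zeta(i\sigma_3\mathbf q'-|q|^2\mathbf q)\bigr]\Psi,
\end{equation}
where $\lambda=\zeta^2$, $\sigma_3=\diag(1,-1)$, $\mathbf q=\bigl[\begin{smallmatrix}0&q\\-\bar q&0\end{smallmatrix}\bigr]$, and $U=-i\lambda\sigma_3+\zeta\mathbf q$. The reciprocal $a(\lambda)$ of the transmission coefficient is conserved. Its zeros and boundary values define a positive measure $\nu$ of total mass $\frac12\|q\|_{L^2}^2$. This trace formula is central to \cite{BP,HKV}. The use of $a$ at low regularity goes back to \cite{KVZ,KT}.

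Our data have infinite mass, and $a$ may have zeros along every ray at every scale. So there is no region of $\lambda$ where perturbation theory applies. Instead, we attach a measure $\nu$ to the transfer matrix across each interval; it controls the increment of $Q$ there. The problem is to control these local measures by the conserved one.

Section~\ref{S:trace} gives a variant of Carleman's formula \cite{Lev} showing that $\nu$ is almost superadditive. The error comes only from much higher frequencies and carries a small constant. This rests on the classical fact that rotation numbers in $SU(1,1)$ are additive up to a bounded error. In Section~\ref{S:cut} we descend through the frequency scales, discarding at each one a small set of points where cutting the line is too costly. In Section~\ref{S:conv} we compare two approximating sequences through the transfer matrix that starts in one solution and ends in the other. This step is similar in spirit to the ordering theorem of de~Branges \cite{dB}.

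\subsection{Colliding solitons}
The negative halves of our results all come from one example: $N$ solitons that start far apart and collide in phase. Throughout, $f^*(\lambda):=\overline{f(\bar\lambda)}$ for scalar functions $f$.

\begin{proposition}\label{P:sol}
For large $N$ there is a solution $q=F'$ of \eqref{DNLS}, with $F(t)$ Schwartz, such that for $t_0=N^2\log^2N$,
\begin{gather}
\|F(-t_0)\|_{H^1}^2\lesssim N,\qquad\|F(-t_0)\|_{L^\infty}\lesssim1,\label{sol1}\\
|F(0,x)|\lesssim e^{-|x|/10}\quad\text{for }|x|\geq2N,\label{sol2}\\
|F(0,x)|\geq N\quad\text{for }|x|\leq\tfrac N{50},\qquad\Bigl|\int F(0,x)\,dx\Bigr|\geq\tfrac16N^2.\label{sol3}
\end{gather}
\end{proposition}

\begin{proof}
Fix a small absolute constant $\delta>0$. Let $\lambda_j=i+\delta j/N$ and $\zeta_j=\sqrt{\lambda_j}$ for $1\leq j\leq N$, and let $\Pi(\lambda)=\prod(1-\lambda/\lambda_j)$. Given points $w_1,\dots,w_N$ on the Riemann sphere, we seek polynomials with $\deg A\leq N$, $\deg B<N$, $A(0)=1$, and
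\begin{equation}\label{interp}
w_jA(\lambda_j)+\zeta_jB(\lambda_j)=0,\qquad A(\bar\lambda_j)-\bar w_j\bar\zeta_jB(\bar\lambda_j)=0.
\end{equation}
We then set $F=B(0)$.

Let $z_j=\zeta_j$, $z_{N+j}=-\bar\zeta_j$, $\omega=-1/\zeta$, and $\omega_k=-1/z_k$. Let $v_j$ and $v_{N+j}$ be unit column vectors parallel to $(w_j,1)$ and $(1,\bar w_j)$. By \eqref{interp}, the row $(A,\zeta B)/\prod(1-\zeta/\bar z_k)$ has the form $(A(0),0)-\sum c_lv_l^*/(\omega-\bar\omega_l)$ and annihilates $v_k$ at $\omega=\omega_k$. Hence
\[
\sum_lc_l\Gamma_{lk}=A(0)v_{k,1},\qquad\Gamma_{lk}:=\frac{v_l^*v_k}{\omega_k-\bar\omega_l},\qquad F=\sum_lc_l\bar v_{l,2}.
\]
The matrix $i\Gamma$ is the entrywise product of a positive definite Cauchy matrix and a Gram matrix with unit diagonal. Schur's product theorem and Cauchy's inversion formula give $\|\Gamma^{-1}\|\leq e^{CN\log N}$. So the square system \eqref{interp} is uniquely solvable, and $F$ is a smooth function on the product of spheres with $C^2$ norm at most $e^{CN\log N}$.

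With $w_j=e^{-2i(\lambda_jx+2\lambda_j^2t)}$, the function $q=F'$ is the classical $N$-soliton solution given by the Darboux transformation; see, for example, \cite{GLL}. To recall why, put
\[
\Psi=\begin{bmatrix}A&\zeta B\\-\zeta B^*&A^*\end{bmatrix}e^{-i(\lambda x+2\lambda^2t)\sigma_3}.
\]
Its determinant is $\Pi\Pi^*$, and at each zero its kernel is independent of $(t,x)$. So $\Psi'\Psi^{-1}$ and $(\partial_t\Psi)\Psi^{-1}$ are polynomials in $\zeta$. Their expansions at $0$ and $\infty$, together with their compatibility, give \eqref{Lax}. For $N=1$,
\[
F=\frac{2i\,w_1\Im\lambda_1}{|\lambda_1|(\zeta_1|w_1|^2+\bar\zeta_1)}.
\]
At $\lambda_1=i$ this yields $|q|^2=8\sech(4x)$, which has mass $2\pi$.

\emph{Time $-t_0$.} If $w_j\in\{0,\infty\}$, then \eqref{interp} says that one of $A,B$ is divisible by $1-\lambda/\lambda_j$ and the other by $1-\lambda/\bar\lambda_j$. Dividing removes the index $j$, multiplies the other $w_k$ by constants, and leaves $F$ unchanged.

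At $t=-t_0$ we have $|w_k|=e^{2(x-x_k)}$, with centers $x_k$ spaced $4\delta N\log^2N$ apart. Where $x_j$ is the nearest center, $F$ and $F'$ therefore differ from those of a single soliton with parameter $\lambda_j$ by at most $e^{CN\log N}\max_{k\neq j}e^{-2|x-x_k|}$. This error tends to zero in $L^2\cap L^\infty$. We obtain \eqref{sol1} and, for small $\delta$, the bound $\|q\|_{L^2}^2\leq7N$, which is conserved.

\emph{Time $0$.} For \eqref{sol2} we use a small-norm argument, as is done for high-order solitons in \cite{BB}. Let $x\leq-2N$ and put
\[
f=A/\Pi^*,\qquad g=B/\Pi,\qquad r=e^{-2i\lambda x}\Pi^*/\Pi.
\]
Let $\gamma$ be the circle $|\lambda-i|=\frac12$. On it, $|r|\leq6^Ne^{-|x|}\leq e^{-|x|/10}$. By \eqref{interp}, $g+\lambda^{-1/2}rf$ is holomorphic inside $\gamma$ and $f-\lambda^{1/2}r^*g$ is holomorphic inside $\bar\gamma$. Also, $g$ is holomorphic outside $\gamma$ with $g(\infty)=0$, while $f$ is bounded and holomorphic outside $\bar\gamma$ with $f(0)=1$. Cauchy's formula gives
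\[
\sup_{\bar\gamma\cup\{0\}}|g|\lesssim e^{-|x|/10}\sup_\gamma|f|,\qquad\sup_\gamma|f-1|\lesssim e^{-|x|/10}\sup_{\bar\gamma}|g|.
\]
As $F=g(0)$, this proves \eqref{sol2} for $x\leq -2N$. For $x\geq2N$, use $f=A/\Pi$, $g=B/\Pi^*$, and $r=e^{2i\lambda x}\Pi^*/\Pi$ in the same way.

At $t=x=0$, all $v_k$ equal $(1,1)/\sqrt2$. The entries of $\Gamma^{-1}$ then sum to $\sum(\omega_k-\bar\omega_k)$, so
\[
|F(0,0)|=2\sum_j|\zeta_j|^{-2}\Im\zeta_j\geq1.4N.
\]
The first claim in \eqref{sol3} follows from $|F(0,x)-F(0,0)|\leq(7N|x|)^{1/2}$. For the second, take $\ell=2N$ in the identity
\[
\int_{-\ell}^\ell F\,dx=\tfrac{4\ell}3F(0)+\tfrac\ell3[F(\ell)+F(-\ell)]-\int_{-\ell}^\ell\bigl(x-\tfrac{2\ell}3\sgn x\bigr)F'\,dx.
\]
By Cauchy--Schwarz and \eqref{sol2}, its modulus is at least $\frac43(2.8-\sqrt7)N^2-o(1)$, and $\frac43(2.8-\sqrt7)>\frac15$.
\end{proof}

\section{Preliminaries}

Let $\DD_R=\{|\lambda|\leq R\}$. For a function $f$ on the upper half-plane $\C_+$, write
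\[
[f]_R=\frac1{R^2}\iint_{\C_+\cap\DD_R}|f|,\qquad\|f\|_{r,R}=\Bigl(\frac1R\int_R^{2R}|f(iy)|^r\,dy\Bigr)^{1/r}.
\]
By H\"older's inequality,
\begin{equation}\label{avg}
\langle f\rangle_R:=\int_0^{\pi/2}\bigl|f\bigl(\tfrac{iR}{\sin\theta}\bigr)\bigr|\,d\theta\lesssim\sum_{k\geq0}2^{-k}\|f\|_{3,2^kR}.
\end{equation}

\subsection{Transfer matrices}
Let $\G$ be the group of matrix functions
\[
T=\begin{bmatrix}A(\lambda)&\zeta B(\lambda)\\-\zeta B^*(\lambda)&A^*(\lambda)\end{bmatrix}\quad\text{with $A,B$ entire, $A(0)=1$, and $\det T=1$.}
\]
The map $Q[T]:=B(0)$ is a homomorphism $\G\to\C$. The solution of \eqref{Lax} with $\Psi(0,0)=I$ lies in $\G$, and $Q(t,x)=Q[\Psi(t,x)]$.

We use the operator norm, so $\|T^{-1}\|=\|T\|\geq1$. The function $\log\|T\|$ depends only on $\lambda$. It is subharmonic, is invariant under $\lambda\mapsto\bar\lambda$, and vanishes for real $\zeta$. At $\zeta=i\eps$ it equals $\eps|Q[T]|+O(\eps^2)$. Harmonic majorization in a half-disc of the $\zeta$-plane thus gives
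\begin{equation}\label{Bern}
R^{1/2}|Q[T]|\lesssim\sup_{\DD_{R/2}}\log\|T\|\lesssim\bigl[\log\|T\|\bigr]_R.
\end{equation}

We write $T\in\G_\ell$ if $\log\|T\|\leq\ell|\Im\lambda|+O(1+|\lambda|^\gamma)$ for some $\gamma<1$, and then set $a=e^{i\ell\lambda}A$. We have $|a|\leq1$ on $\R_+$ and $|a|^2=1+|\zeta B|^2$ on $\R_-$. Define the continuous function
\[
\xi(\kappa)=-\arg a(-\kappa)\quad\text{for }\kappa\geq0,\qquad\xi(0)=0.
\]
Subscripts indicate the matrix to which such objects belong. If $T_i\in\G_{\ell_i}$, then $T_2T_1\in\G_{\ell_1+\ell_2}$ has upper left entry $A_2A_1-\lambda B_2B_1^*$. The first term dominates on $\R_-$, so
\begin{equation}\label{quasi}
|\xi_{T_2T_1}-\xi_{T_1}-\xi_{T_2}|<\tfrac\pi2.
\end{equation}

\subsection{The spectral measure}
Let $\lambda_j$ be the zeros of $a$ in $\C_+$, with multiplicity. Define a positive measure on $\overline{\C_+}$, and its mass at scale $R$, by
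\[
\nu=\sum_j2\arg(\lambda_j)\,\delta_{\lambda_j}-\frac{\log|a(k)|}{\pi k}\,dk\big|_\R,\qquad m(R)=\int\min\bigl(1,\tfrac R{|k|}\bigr)\,d\nu(k).
\]
Note that $m$ is nondecreasing and
\begin{equation}\label{mnu}
m(R)=R\int_R^\infty\nu(\DD_r)\,r^{-2}\,dr.
\end{equation}
The growth condition places $a$ in the Nevanlinna class of $\C_+$. Hence (see \cite{Lev}) there is $\mu\geq0$ with
\[
\log|a(\lambda)|=-\mu\Im\lambda+\sum_j\log\Bigl|\frac{\lambda-\lambda_j}{\lambda-\bar\lambda_j}\Bigr|-\int_\R\frac{k\Im\lambda}{|k-\lambda|^2}\,d\nu(k).
\]
We call $T$ \emph{tame} if $\mu=0$ and $m(R)=O(R^\gamma)$ as $R\to\infty$ for some $\gamma<1$.

Let $P$ be the Poisson integral of $\log^+|a|$, and put $e=\bigl|\log\|T\|-\ell\Im\lambda\bigr|$. On $\R$ we have $\|T\|\leq2\max(1,|a|)$, so the Phragm\'en--Lindel\"of principle yields
\begin{equation}\label{PL}
\log|a|\leq\log\|T\|-\ell\Im\lambda\leq\log2+P,\qquad P(\lambda)\lesssim\tfrac{|\lambda|}{\Im\lambda}\,m(|\lambda|)
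\end{equation}
in $\C_+$.

Suppose $\mu=0$. In either of the norms $[\,\cdot\,]_R$ and $\|\cdot\|_{r,R}$, $1\leq r<\infty$, the $j$th Blaschke term is $O(\sin(\arg\lambda_j)\min(1,R/|\lambda_j|))$, and the kernel at $k$ is $O(\min(1,R/|k|))$. By dominated convergence, $[\log|a|]_R=o(R)$ as $R\to\infty$. By Minkowski's inequality, \eqref{PL}, and \eqref{Bern},
\begin{gather}
\bigl[e+|\log|a||\bigr]_R+\bigl\|e+|\log|a||\bigr\|_{r,R}\lesssim_r1+m(R),\label{e}\\
|Q[T]|\lesssim R^{-1/2}\bigl(1+\ell R+m(R)\bigr).\label{inc}
\end{gather}

\subsection{Jost solutions}
Let $q\in L^1\cap L^\infty$. For $J=[u,v]$, let $T_J$ be the transfer matrix of $\Psi'=U\Psi$ from $u$ to $v$. Then $T_J\in\G_{|J|}$; indeed,
\begin{equation}\label{L1}
\log\|T_J\|\leq|J||\Im\lambda|+|\lambda|^{1/2}\|q\|_{L^1(J)},\qquad|\xi_J(\kappa)|\leq\kappa^{1/2}\|q\|_{L^1(J)}.
\end{equation}
The first bound is Gr\"onwall's inequality. The second holds because $\partial_v\log a_J=\zeta qT_{21}/T_{11}$ and $|T_{21}|\leq|T_{11}|$ on $\R_-$.

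We use the following standard facts; see \cite{KN} and \cite[\S2]{BP}. For $\lambda\in\C_+$, the limits
\[
\phi_-(x)=\lim_{n\to\infty}e^{i\lambda(x+n)}T_{[-n,x]}\bigl[\begin{smallmatrix}1\\0\end{smallmatrix}\bigr],\qquad\phi_+(x)=\lim_{n\to\infty}e^{i\lambda(n-x)}T_{[x,n]}^{-1}\bigl[\begin{smallmatrix}0\\1\end{smallmatrix}\bigr]
\]
exist and are holomorphic. Let $\Omega$ be the matrix with columns $\phi_-,\phi_+$, and let $a(\lambda;q)=\det\Omega$. Then $e^{2in\lambda}T_{[-n,n]}\to\diag(a,0)$ in $\C_+$, and $a_{[-n,n]}\to a$ locally uniformly in $\overline{\C_+}$. With $D=-i\partial_x$,
\begin{equation}\label{det}
a(\lambda;q)=\det\bigl[1+(\lambda+D)^{-1}q\,\tfrac\lambda{\lambda-D}\,\bar q\bigr].
\end{equation}
For Schwartz solutions, $a$ is conserved and
\begin{equation}\label{evol}
\Psi(t,x)=\Omega(t,x)\,e^{-i(\lambda x+2\lambda^2t)\sigma_3}\,\Omega(0,0)^{-1}.
\end{equation}
We measure the angle between the Jost solutions by $G:=\log(|\phi_-||\phi_+|/|a|)\geq0$.

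\section{A localized trace formula}\label{S:trace}

Fix a smooth nonincreasing function $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and let $\chi_\rho=\chi(|\cdot|/\rho)$.

\begin{lemma}\label{L:trace}
For each $L\geq2$ there is a decreasing function $W:(0,\infty)\to(0,\frac\pi4)$, with $|\kappa^kW^{(k)}(\kappa)|\lesssim_{k,L}\min(\kappa^{1/4},\kappa^{-1})$ for $k\geq1$, such that the following hold uniformly in $L$ and $R>0$.

\textup{(i)} Let $T\in\G_\ell$, and suppose that
\[
\Xi_R:=\limsup_{\rho\to\infty}\ -\!\int_0^\infty\xi(R\kappa)\,(W\chi_\rho)'(\kappa)\,d\kappa<\infty.
\]
Then $\mu=0$ and $\nu(\DD_R)\lesssim\Xi_R+\langle\log^+|a|\rangle_{LR}$.

\textup{(ii)} Let $T_i\in\G_{\ell_i}$ for $0\leq i\leq n$, and suppose that $T=T_n\cdots T_0$ is tame. Put $\Delta=\sum\log\|T_i\|-\log\|T\|$. Then each $\mu_{T_i}=0$ and
\begin{equation}\label{super}
\sum_i\nu_{T_i}(\DD_R)\lesssim\sum_{k\geq0}2^{-k}m_T(2^kLR)+n+L^{-1/4}\langle\Delta\rangle_{LR}.
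\end{equation}
\end{lemma}

\begin{proof}
By scaling, take $R=1$. The relation $2L/\lambda=z^{-1}-z$ maps $\C_+\setminus[iL,i\infty)$ conformally onto the upper half of the unit disc. The point $z=e^{i\theta}$ corresponds to $\lambda=iL/\sin\theta$. Write $z=\varrho^4e^{i\theta}$ and $\eps=L^{-1/4}$, and set
\[
h=-\arg Z,\qquad Z=1+\eps(z^{1/4}+z^{-1/4}).
\]
Direct computation gives
\[
\tan h=\frac{\eps(\varrho^{-1}-\varrho)\sin\frac\theta4}{1+\eps(\varrho^{-1}+\varrho)\cos\frac\theta4},\qquad
\partial_\theta h=\frac{\eps(\varrho^{-1}-\varrho)\bigl[\cos\frac\theta4+\eps(\varrho^{-1}+\varrho)\bigr]}{4|Z|^2}.
\]
So $h/\theta$ and $\partial_\theta h$ are both comparable to $\eps(1-\varrho^2)/(\varrho+\eps)$. This quantity is $O(\min(1,L/|\lambda|))$, and it is comparable to $1$ on $\DD_1$, where $\varrho\leq\eps$. The angle $\vartheta=\arg\lambda$ satisfies $\tan\vartheta=\frac{1+|z|^2}{1-|z|^2}\tan\theta$. It follows that the function $H$, equal to $h/\vartheta$ in $\C_+$ and to $\partial_\vartheta h$ on $\R$, obeys
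\begin{equation}\label{H}
1_{\DD_1}\lesssim H\lesssim\min(1,L/|\lambda|).
\end{equation}

The function $h$ vanishes on $\R_+$ and on the slit. On $|z|=1$ we have $0\leq-\partial_{|z|}h\leq\eps/2$. Hence the distributional Laplacian of $h$ in $\C_+$ is a positive measure $\varpi$ on the slit, with $\int|f|\,d\varpi\leq L^{-1/4}\langle f\rangle_L$. Moreover, $|h|+|\lambda||\nabla h|\lesssim_L|\lambda|^{-1}$ for $|\lambda|\geq2L$.

Let $W(\kappa)=h(-\kappa)$. It decreases from $\frac\pi4$ to $0$. It is analytic in $\kappa^{1/4}$ near $0$ and in $\kappa^{-1}$ near $\infty$, where $W\sim c_L/\kappa$ with $c_L>0$. This gives the derivative bounds.

Suppose first that $\mu=0$, and apply Green's formula to $\log|a|$ and $h\chi_\rho$ in $\C_+$. The origin contributes nothing, because $\log|a|=O(|\lambda|)$. Zeros on $\R_+$ or on the slit contribute nothing, because $h$ vanishes there. On $\R_-$, the Cauchy--Riemann equations identify the outward normal derivative of $\log|a|$ with $\xi'$. Interior terms containing derivatives of $\chi_\rho$ are $O_L(\rho^{-1}[\log|a|]_{2\rho})=o(1)$. After integrating by parts on $\R_-$, we find that as $\rho\to\infty$,
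\begin{equation}\label{Green}
\pi\int H\chi_\rho\,d\nu=-\int_0^\infty\xi\,(W\chi_\rho)'\,d\kappa+\int\chi_\rho\log|a|\,d\varpi+o(1).
\end{equation}

For general $\mu$, apply \eqref{Green} to $e^{-i\mu\lambda}a$. Its phase is $\xi-\mu\kappa$, and the logarithm of its modulus is at most $P=O(1+|\lambda|^\gamma)$. The left side is nonnegative and $-\int\kappa(W\chi_\rho)'=\int W\chi_\rho\to\infty$. So $\Xi_1<\infty$ forces $\mu=0$. Now (i) follows from \eqref{H} and \eqref{Green}.

For (ii) we may assume $n\geq1$. The preceding argument applies equally to $b=\prod a_{T_i}$, for which $\mu$, $\nu$, and $\xi$ are the sums of those of the factors. As $T$ is tame, \eqref{avg}, \eqref{e}, and \eqref{H} show that all terms in \eqref{Green} for $a_T$ stay bounded. By \eqref{quasi}, the $\xi$-terms for $b$ and $a_T$ differ by at most $n\pi^2/8$. Thus $\mu=0$ for $b$, and we may subtract the two identities. It remains to use \eqref{H}, \eqref{avg}, \eqref{e}, and
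\[
\log|b/a_T|\leq\Delta+e_T+|\log|a_T||.\qedhere
\]
\end{proof}

By (i), \eqref{L1}, and \eqref{mnu}, every $T_J$ is tame, with
\begin{equation}\label{crude}
m_J(R)\lesssim R^{1/2}\|q\|_{L^1(J)}.
\end{equation}

We need a bound in terms of a Sobolev norm. From now on, fix $\frac12<\alpha<1$ and $\beta=\frac{3+\alpha}4$; implicit constants may depend on $\alpha$. Let
\[
M_R(q)=\int\bigl(1+\tfrac{|\eta|}R\bigr)^{-\alpha}|\hat q(\eta)|^2\,d\eta.
\]
Then $M_R$ increases with $R$, while $R^{-\alpha}M_R$ decreases.

\begin{lemma}\label{L:data}
Let $q\in L^1\cap L^\infty$, $a=a(\cdot\,;q)$, and $L=2$. Then $\log|a(iR)|\leq CM_R(q)$ and $\Xi_R\leq CM_R(q)$ for all $R>0$.
\end{lemma}

\begin{proof}
As in \cite[Lemma~4.1]{KVZ}, a computation in Fourier variables gives
\begin{equation}\label{HS}
\bigl\|(1+|D|)^{-\frac12}q(1+|D|)^{-\frac12}\bigr\|_{\mathfrak I_2}^2\lesssim\int\frac{\log(2+|\eta|)}{1+|\eta|}|\hat q(\eta)|^2\,d\eta\lesssim M_1(q).
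\end{equation}
With \eqref{det} and scaling, this proves the first claim. For the second, we will show that
\begin{equation}\label{bump}
\int\xi\varphi\,d\kappa\leq C\|\varphi\|_{C^4}M_1(q)\quad\text{for }0\leq\varphi\in C_c^\infty(1,4).
\end{equation}
This suffices: scaling and a dyadic partition of $-W'\geq0$ then bound $\Xi_R$ by $C\sum_k\min(2^{k/4},2^{-k})M_{2^kR}\lesssim M_R$.

We use the monotonicity familiar from the theory of the spectral shift. Let $E=[-5,0]$ and $r_*(\eta)=24/(1+|\eta|)$. For a real symbol $r$ with $|r|\leq r_*$ and for $\lambda\in\C_+$, put
\[
V=q\Bigl[\frac{D\,1_E(D)}{\lambda-D}+r(D)\Bigr]\bar q.
\]
Then $\Im V\geq0$, so $\lambda+D+cV$ is invertible for all $c\geq0$. Hence the eigenvalues $z_j$ of the trace class operator $(\lambda+D)^{-1}V$ avoid $(-\infty,0)$. The function
\[
\Theta(\lambda,r):=-\sum_j\operatorname{Arg}(1+z_j)
\]
is therefore the branch of $-\arg\det[1+c(\lambda+D)^{-1}V]$ reached by continuation from $c=0$ to $c=1$. In particular, it is harmonic in $\lambda$. We need three further properties.

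First, $|\operatorname{Arg}(1+z)|\leq\pi|z|$. So Weyl's inequality and \eqref{HS} give
\[
|\Theta(\lambda,r)|\lesssim(\Im\lambda)^{-2}M_1(q)\quad\text{for }|\lambda|\leq5.
\]

Second, $\Theta$ is nondecreasing in $r$. Indeed, it is continuous in $r\in L^2$, and its derivative in an integrable direction $\dot r\geq0$ is $-\Im\tr[(\lambda+D+V)^{-1}q\,\dot r(D)\bar q]\geq0$.

Third, write $\frac\lambda{\lambda-\eta}=\frac{\eta1_E}{\lambda-\eta}+r_\lambda(\eta)$. For $1\leq\kappa\leq4$, the symbol $r_{-\kappa}$ is real, $|r_{-\kappa}|\leq r_*$, and $\|r_{-\kappa+iy}-r_{-\kappa}\|_{L^2}\lesssim y$. We claim that $\Theta(-\kappa+iy,r_{-\kappa})\to\xi(\kappa)$ uniformly as $y\downarrow0$. To see this, write each determinant using Fourier multipliers sandwiched between factors of modulus $|q|^{1/2}$. The kernels of $(\lambda\pm D)^{-1}$ are bounded by $1$, so these sandwiched operators stay bounded in $\mathfrak I_2$, and replacing $r_{-\kappa}$ by $r_\lambda$ changes them by $O(y)$. By \eqref{det}, the determinant with coupling $c$ thus converges to $a(-\kappa;\sqrt c\,q)$, uniformly in $\kappa$ and $c\in[0,1]$. This limit is continuous on $\{\kappa\geq0,\ 0\leq c\leq1\}$, has modulus at least $1$, and equals $1$ when $c\kappa=0$. So the branches of the argument agree, which proves the claim.

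Consequently, $\int\xi\varphi\leq\liminf_{y\downarrow0}f(y)$, where $f(y)=\int\Theta(-\kappa+iy,r_*)\varphi(\kappa)\,d\kappa$. By harmonicity, $|f(y)|+|f^{(4)}(y)|\lesssim y^{-2}\|\varphi\|_{C^4}M_1(q)$ for $y\leq2$. Taylor's formula at $y=1$ now gives \eqref{bump}.
\end{proof}

Characteristic functions of intervals are uniformly bounded multipliers on $H^{-\alpha/2}$; see \cite{Str}. By scaling, $M_R(q1_J)\lesssim M_R(q)$. Lemmas~\ref{L:trace}(i) and~\ref{L:data} therefore give
\begin{equation}\label{time0}
m_J(R)\lesssim M_R(q)\quad\text{for all bounded intervals }J.
\end{equation}
By \eqref{PL}, \eqref{e}, and Fatou's lemma, it follows that for all $x\in\R$,
\begin{equation}\label{Jost0}
\log^+|\phi_\pm(x)|\lesssim1+\tfrac{|\lambda|}{\Im\lambda}M_{|\lambda|}(q),\qquad\bigl[\log^+|\phi_\pm(x)|+|\log|a||\bigr]_R\lesssim1+M_R(q).
\end{equation}

\section{Cutting the line}\label{S:cut}

The bounds \eqref{time0} and \eqref{Jost0} are useful only at time zero, since $M_R(q(t))$ may be much larger than $M_R(q(0))$. We now recover them from the conserved measure alone, off a small set.

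For fixed $\lambda$, let $d(u,v)=\log\|T_J\|$, where $J$ has endpoints $u$ and $v$. This is half the distance between the images of $\Psi(u)^{-1}$ and $\Psi(v)^{-1}$ in hyperbolic space $SL_2(\C)/SU(2)$. So the Gromov product
\[
g_x(u,v)=\tfrac12\bigl[d(u,x)+d(x,v)-d(u,v)\bigr]\geq0
\]
satisfies, with an absolute constant $c_0$ (see \cite[Ch.~III.H]{BH}),
\begin{equation}\label{Gromov}
g_x(u,v)\geq\min\{g_x(u,w),g_x(w,v)\}-c_0.
\end{equation}

\begin{proposition}\label{P:cut}
Let $q$ be bounded on $I=[x_-,x_+]$ and let $1\leq\tau\leq K$. Suppose $m_I(R)\leq K(R/R_0)^\alpha$ for all $R\geq R_0$. Then there is a measurable set $Y\subset I$ with
\begin{equation}\label{small}
|I\setminus Y|\lesssim\tfrac\tau{R_0}\bigl(\tfrac K\tau\bigr)^{1/\beta}
\end{equation}
such that for all $R\geq R_0$,
\begin{align}
m_J(R)&\lesssim K(R/R_0)^\alpha&&\text{if }\partial J\subset Y\cup\partial I,\label{a}\\
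m_J(R)&\lesssim\tau(1+R|J|/\tau)^\beta&&\text{if }\partial J\subset Y,\label{b}\\
\|g_x(x_-,x_+)\|_{3,R}&\lesssim\tau&&\text{if }x\in Y.\label{c}
\end{align}
\end{proposition}

\begin{proof}
Let $R_j=2^jR_0$, and let $C_1\geq1$ be a constant to be chosen. We construct sets $Y_0\subset Y_1\subset\cdots$ by descending induction. Given $Y_{j+1}$, define
\[
X(x)=\tfrac{R_j}\tau\,|Y_{j+1}\cap(-\infty,x]|\qquad\text{and}\qquad|J|_*=1+|X(J)|.
\]
Call an interval $J$ with $\partial J\subset Y_{j+1}\cup\partial I$ \emph{heavy} if $m_J(R_j)>C_1\tau|J|_*^\beta$. The \emph{shadow} of $J$ is the closed $|J|_*$-neighborhood of $X(J)$. Let $Y_j$ consist of those $x\in Y_{j+1}$ for which $X(x)$ lies in the shadow of no heavy interval.

We start with $Y_j=(x_-,x_+)$ for all large $j$. This is consistent with the rule above: by \eqref{crude}, $m_J(R)\lesssim_{q,I}R^{1/2}|J|^\beta$, so no interval is heavy when $j$ is large. We take $Y=Y_0$. Then \eqref{b} holds by construction.

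\emph{Step 1.} We claim that there is $C_2=C_2(C_1)$ such that
\begin{equation}\label{step1}
\|g_x(u,v)\|_{3,R_j}\leq C_2\tau\quad\text{whenever }x\in Y_j,\ \ u,v\in Y_{j+1}\cup\partial I,\ \ u<x<v.
\end{equation}
Subtract a constant so that $X(x)=0$, and let $\lambda=iy$ with $y$ uniformly distributed in $[R_j,2R_j]$. An interval whose shadow contains $0$ is not heavy. For such $J$, Chebyshev's inequality and \eqref{e} with $r=4/(1-\beta)$ give
\begin{equation}\label{Cheb}
\operatorname{Prob}\bigl(e_J>\tfrac1{12}\tau\Lambda\bigr)\lesssim_{C_1}\Lambda^{-4}\quad\text{if }|J|_*\leq9\Lambda.
\end{equation}

Fix a large $\Lambda$. If $X(v)\leq4\Lambda$, put $v_0=v$. Otherwise, as $X(Y_{j+1})$ is dense in $X(I)$, we can choose $v_0<\dots<v_k=v$, with $v_i\in Y_{j+1}$ for $i<k$, so that
\[
\Lambda\leq X(v_0)\leq4\Lambda\qquad\text{and}\qquad2\leq X(v_{i+1})/X(v_i)\leq4.
\]
The shadows of $[x,v_i]$, $[x,v_{i+1}]$, and $[v_i,v_{i+1}]$ contain $0$. Apply \eqref{Cheb} to them with $X(v_i)$ in place of $\Lambda$. Outside an event of probability $O(\Lambda^{-4})$, we get for all $i$ that
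\[
g_x(v_i,v_{i+1})\geq y(v_i-x)-\tfrac18\tau X(v_i)\geq\tfrac12\tau X(v_i)\geq2^{i-1}\tau\Lambda.
\]
Iterating \eqref{Gromov} then gives $g_x(v_0,v)\geq\min_i[2^{i-1}\tau\Lambda-c_0(i+1)]\geq\frac14\tau\Lambda$.

Choose $u_0$ symmetrically. By \eqref{Cheb}, we also have
\[
g_x(u_0,v_0)\leq\tfrac12\bigl(e_{[u_0,x]}+e_{[x,v_0]}+e_{[u_0,v_0]}\bigr)\leq\tfrac18\tau\Lambda
\]
outside an event of probability $O(\Lambda^{-4})$. Apply \eqref{Gromov} to the chain $u_0,u,v,v_0$, omitting repeated points. This forces $g_x(u,v)\leq\frac18\tau\Lambda+2c_0$. Thus $\operatorname{Prob}(g_x(u,v)>\tau\Lambda)\lesssim_{C_1}\Lambda^{-4}$, which proves \eqref{step1} and hence \eqref{c}.

\emph{Step 2.} Partition $I$ by $n$ points $x_1<\dots<x_n$ of $Y_{j+1}$, and let $x_{n+1}=x_+$. For the resulting factorization of $T_I$ we have $\Delta=2\sum_ig_{x_i}(x_-,x_{i+1})$. The $x_i$ belong to $Y_l$ for every $l>j$. So \eqref{step1} and \eqref{avg} give $\langle\Delta\rangle_{LR}\lesssim nC_2\tau$ for $R\geq R_j$ and $L\geq2$. We choose $L=2+C_2^4$ in \eqref{super} and use \eqref{mnu}. Summing over the intervals of the partition, we obtain
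\begin{equation}\label{step2}
\sum_Jm_J(R_j)\leq C(L)K2^{j\alpha}+C_0n\tau,
\end{equation}
where $C_0\geq1$ \emph{does not depend on} $C_1$. We now fix $C_1=4C_0$. The case $n\leq2$ gives \eqref{a}.

\emph{Step 3.} Take $k$ heavy intervals with disjoint shadows. They are disjoint, so they belong to a partition with $n\leq2k$. The last term in \eqref{step2} is then at most half of their total mass. Hence $\sum|J|_*^\beta\lesssim K2^{j\alpha}/\tau$, and so $\sum|J|_*\lesssim(K2^{j\alpha}/\tau)^{1/\beta}$. By the Vitali covering lemma,
\[
|Y_{j+1}\setminus Y_j|\lesssim\tfrac\tau{R_j}(K2^{j\alpha}/\tau)^{1/\beta}.
\]
Since $\alpha<\beta$, summing in $j$ gives \eqref{small}.
\end{proof}

\begin{corollary}\label{C:flow}
Let $q$ be a Schwartz solution, $t\in\R$, and $I$ a bounded interval. Let $K\geq1+M_{R_0}(q(0))$ and $1\leq\tau\leq K$. There is a set $Y\subset I$ satisfying \eqref{small} such that \eqref{a} and \eqref{b} hold for $q(t)$ whenever $\partial J\subset Y$, and
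\begin{equation}\label{Jostt}
\bigl[\log^+|\phi_\pm(t,x)|\bigr]_R\lesssim K(R/R_0)^\alpha,\qquad\|G(t,x)\|_{3,R}\lesssim\tau
\end{equation}
for all $x\in Y$ and $R\geq R_0$. The constants depend only on $\alpha$.
\end{corollary}

\begin{proof}
Consider $q(t)$ on $I_n=[-n,n]$. We use Lemma~\ref{L:trace}(i), dominated convergence based on \eqref{L1}, the conservation of $a$, and Lemma~\ref{L:data}. These give, for each $R\geq R_0$,
\[
\limsup_{n\to\infty}\nu_{I_n}(\DD_R)\lesssim M_R(q(0))\leq K(R/R_0)^\alpha.
\]
As $\alpha>\frac12$, \eqref{crude} covers all but finitely many dyadic $R$, uniformly in $n$. So Proposition~\ref{P:cut} applies on $I_n$, with $CK$ in place of $K$, for all $n\geq n_0$. We may assume $I\subset I_{n_0}$.

Call the resulting sets $Y^n$, and let $Y=I\cap Y^{n_0}\cap\limsup_nY^n$. Fatou's lemma gives \eqref{small}. Given $x\in Y$, let $n\to\infty$ along those $n$ for which $x\in Y^n$. Then \eqref{Jostt} follows from Fatou's lemma, \eqref{e}, \eqref{a}, \eqref{c}, and the inequality $G\leq\liminf2g_x(-n,n)$, valid wherever $a\neq0$.
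\end{proof}

\section{Convergence in measure}\label{S:conv}

\begin{proposition}\label{P:conv}
Let $s>-\frac12$. Let $q_n^1$ and $q_n^2$ be Schwartz solutions whose initial data converge weakly in $H^s$ to the same limit, and let $t_n^1,t_n^2\to t$. Then $Q_n^1(t_n^1)-Q_n^2(t_n^2)\to0$ in measure on bounded intervals.
\end{proposition}

\begin{proof}
Take $\alpha>-2s$, so that $M_R(q_n^j(0))=O(R^\alpha)$ for $R\geq1$, uniformly in $n$. Suppose that, along a subsequence, the difference exceeds $\eps$ in modulus on sets $Z_n$ of measure greater than $\eps$, all contained in one bounded interval.

Apply Corollary~\ref{C:flow} to $q_n^j(t_n^j)$ on the $1$-neighborhood of that interval, with $\tau=1$ and $K=CR_0^\alpha$. Since $\alpha<\beta$, we can fix $R_0\geq1$ so large that the resulting sets $Y_n^j$ omit measure less than $\eps/4$. Fix $0<\ell\leq1/R_0$. There are then points
\[
v_n\in Z_n\cap Y_n^2\quad\text{with}\quad v_n-\ell,\ v_n,\ v_n+\ell\in Y_n^1.
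\]
Define
\[
T_{1,n}=\Psi_n^2(t_n^2,v_n)\Psi_n^1(t_n^1,v_n-\ell)^{-1},\qquad T_{2,n}=\Psi_n^1(t_n^1,v_n+\ell)\Psi_n^2(t_n^2,v_n)^{-1}.
\]
By \eqref{inc} and \eqref{b} with $R=1/\ell$, the increment of $Q_n^1(t_n^1)$ across $[v_n-\ell,v_n]$ is at most $C\sqrt\ell$. We will show that a subsequential limit $T_1$ of $T_{1,n}$ satisfies
\begin{equation}\label{goal}
|Q[T_1]|\leq C\sqrt\ell,
\end{equation}
where both constants depend only on $\alpha$. Then $\eps\leq2C\sqrt\ell$, which is a contradiction for small $\ell$. Below, constants in $O(\cdot)$ may depend on all parameters, while those in $\lesssim$ depend only on $\alpha$.

\emph{Step 1: Compactness.} We use \eqref{Jost0}, \eqref{Jostt}, \eqref{evol}, subharmonicity, and Montel's theorem. After passing to a subsequence, $v_n$ converges, and $T_{i,n}\to T_i\in\G$ locally uniformly in $\zeta$. Likewise, the matrices $\Omega_n^j(0,0)$, $\Omega_n^1(t_n^1,v_n\pm\ell)$, and $\Omega_n^2(t_n^2,v_n)$ converge locally uniformly in $\C_+$. Call the limits $\Omega^j$, $\Omega_\pm$, and $\Omega_0$. By Fatou's lemma they inherit \eqref{Jost0} and \eqref{Jostt}. In particular, their determinants do not vanish identically.

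For each $x$, the two sequences $\Psi_n^j(0,x)$ have a common limit. Indeed, they are locally bounded in $\zeta$ by \eqref{time0}, \eqref{e}, and \eqref{Bern}, so it suffices to consider their Taylor coefficients. These are iterated integrals of the data. For $-\frac12<s'<\min(s,0)$, the data converge strongly in $H^{s'}_\loc$, and $(q,f)\mapsto\int_0^xqf$ is continuous from $H^{s'}_\loc\times H^{1+s'}_\loc$ to $H^{1+s'}_\loc$.

By \eqref{evol} and \eqref{Jost0}, this common unimodular limit maps the second columns of both $\Omega^1$ and $\Omega^2$ to vectors of size $O(e^{-x\Im\lambda})$. Letting $x\to+\infty$ shows that these columns are parallel. Letting $x\to-\infty$ does the same for the first columns. Thus $E=(\Omega^2)^{-1}\Omega^1$ is diagonal, and the time evolution in \eqref{evol} cancels:
\begin{equation}\label{diag}
T_1=\Omega_0\,e^{-i\ell\lambda\sigma_3}E\,\Omega_-^{-1},\qquad T_2=\Omega_+\,e^{-i\ell\lambda\sigma_3}E^{-1}\,\Omega_0^{-1}.
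\end{equation}

\emph{Step 2: A qualitative bound.} By \eqref{diag}, $\bigl[(\log\|T_i\|-\ell\Im\lambda)_+\bigr]_R=O(R^\alpha)$. Let $\gamma=\frac{2+\alpha}3<\beta$. Averaging the subharmonic function $\log\|T_i\|$ over a disc of radius $|\lambda|^\gamma$ gives
\[
\log\|T_i\|\leq\ell|\Im\lambda|+O(1+|\lambda|^\gamma),
\]
so $T_i\in\G_\ell$.

The product $T=T_2T_1$ is the limit of the transfer matrices of $q_n^1(t_n^1)$ across $[v_n-\ell,v_n+\ell]$. By Hurwitz's theorem and Fatou's lemma, it inherits \eqref{a} and \eqref{b}. By \eqref{e}, it also inherits $[\log|a_T|]_R=O(R^\alpha)$, whence $\mu_T=0$. So $T$ is tame and
\begin{equation}\label{mT}
m_T(R)\lesssim(R\ell)^\beta\quad\text{for }R\ell\geq1.
\end{equation}
We apply \eqref{super} with $L=2$. Here $\Delta\leq e_T+O(1+|\lambda|^\gamma)$, so both $T_i$ are tame and
\[
\mathfrak m(R):=m_{T_1}(R)+m_{T_2}(R)=O(R^\gamma)\quad\text{for }R\geq1.
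\]

\emph{Step 3: A quadratic bound on $\Delta$.} Let $\lambda=iy$ avoid the zeros of the determinants. Let $\mathbf e=e_{T_1}+e_{T_2}+e_T$, so that $\Delta\leq\mathbf e$. Let $\mathbf G$ be $\log2$ plus the sum of the functions $G$ belonging to $\Omega_-,\Omega_0,\Omega_+$.

Rescale the columns of each of these three matrices to have equal length and determinant one. Its squared norm is then at most $2e^G$. By \eqref{diag}, there are real numbers $b_1,b_2$ such that $\log\|T_1\|$, $\log\|T_2\|$, and $\log\|T\|$ lie within $\mathbf G$ of $|b_1|$, $|b_2|$, and $|b_1+b_2|$, respectively.

If $b_1b_2\geq0$, then $\Delta\leq3\mathbf G$. Otherwise $|b_1+b_2|=\bigl||b_1|-|b_2|\bigr|$, which gives $2\ell y\leq\mathbf e+3\mathbf G$. In that case either $\mathbf e\geq\ell y$ or $\mathbf e\leq3\mathbf G$. In all cases,
\begin{equation}\label{quad}
\Delta\leq3\mathbf G+\frac{\mathbf e^2}{\ell y}.
\end{equation}

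\emph{Step 4: Bootstrap.} For $\Lambda\geq1$, let $S(\Lambda)=\sup_{R\ell\geq\Lambda}\mathfrak m(R)/(R\ell)^\beta$. For $R\ell\geq\Lambda$, we combine \eqref{quad}, \eqref{Jostt}, \eqref{mT}, and \eqref{e} with $r=6$ to get
\[
\|\Delta\|_{3,R}\lesssim1+\Lambda^{\beta-1}(1+S(\Lambda))^2(R\ell)^\beta.
\]
Inserting this into \eqref{super} and using \eqref{avg}, \eqref{mnu}, and \eqref{mT}, we find
\[
S(\Lambda)\leq C+C\Lambda^{\beta-1}(1+S(\Lambda))^2\quad\text{with }C=C(\alpha).
\]
By Step 2, $S(\Lambda)\to0$ as $\Lambda\to\infty$. As $\mathfrak m$ is nondecreasing, $S(\Lambda)\leq2S(2\Lambda)$. Choose $\Lambda_0$ with $\Lambda_0^{\beta-1}(1+4C)^2\leq1$. For $\Lambda\geq\Lambda_0$, the bound $S(2\Lambda)\leq2C$ then implies $S(\Lambda)\leq2C$. By descending induction, $S(\Lambda_0)\leq2C$. Finally, \eqref{inc} with $R=\Lambda_0/\ell$ gives \eqref{goal}.
\end{proof}

\section{Proofs of the main theorems}

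\begin{proof}[Proof of the positive statements in Theorems~\ref{t:main} and~\ref{t:p}]
Let $b=-2s_p\in(\frac12,1)$, so that $p(b-\frac12)=1-b$, and take $\alpha>b$. Consider a set of Schwartz data that is precompact in $H^{s_p}$, or bounded in $H^s$ for some $s>s_p$. We first show that $|Q(t)|^p$ is uniformly integrable on any bounded interval $I_0$, for $t$ in any bounded set. Constants may now depend on these sets.

For dyadic $R\geq1$, write $1+M_R(q(0))=c_RR^b$. Then
\[
\sum_{R\geq R_1}c_R\lesssim R_1^{-b}+\int(R_1+|\eta|)^{-b}|\hat q(0,\eta)|^2\,d\eta.
\]
This is bounded and tends to zero as $R_1\to\infty$, uniformly over our data.

Apply Corollary~\ref{C:flow} on a large interval $I\supset I_0$, with $R_0=R$ and $\tau=K=c_RR^b$. The resulting set $Y_R$ satisfies $|I\setminus Y_R|\lesssim c_RR^{b-1}$, with a constant independent of $I$. Given $x_R\in I_0\cap Y_R$, we can therefore choose successively
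\[
x_{r/2}\in Y_r\cap Y_{r/2}\quad\text{with}\quad|x_{r/2}-x_r|\lesssim r^{b-1},\qquad r=R,\tfrac R2,\dots,2.
\]
The total displacement is bounded, so these points stay well inside $I$ if $I$ is large enough. By \eqref{inc} and \eqref{a}, $|Q(t,x_r)-Q(t,x_{r/2})|\lesssim r^{b-1/2}$. By \eqref{Bern}, \eqref{evol}, \eqref{Jost0}, and \eqref{Jostt}, $|Q(t,x_1)|\lesssim1$. Summing gives $|Q(t)|\leq CR^{b-1/2}$ on $I_0\cap Y_R$. Hence
\[
\int_{I_0\cap\{|Q(t)|>CR_1^{b-1/2}\}}|Q(t)|^p\,dx\lesssim\sum_{R\geq R_1}R^{p(b-\frac12)}c_RR^{b-1}=\sum_{R\geq R_1}c_R,
\]
which is the required uniform integrability.

Now let $t_n\to t$, and let Schwartz data converge to $q_0$, either strongly in $H^{s_p}$ or weakly in $H^s$ with $s>s_p$. Proposition~\ref{P:conv}, applied to pairs of subsequences, and Vitali's convergence theorem show that $Q_n(t_n)$ converges in $L^p_\loc$ to a limit depending only on $(t,q_0)$. This defines the extension.

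For a convergent sequence of general data, replace the $n$th term by a Schwartz function within $1/n$ of it in norm, whose primitive at time $t_n$ is also within $1/n$ in a metric for $L^p_\loc$. This proves both continuity statements in Theorem~\ref{t:p}. For Theorem~\ref{t:main}, take $p=1$ and differentiate in $x$.
\end{proof}

\begin{proof}[Proof of the negative statements and of Proposition~\ref{P:loss}]
Failure for one $s$ implies failure for all smaller $s$, so we may assume $-\frac12<s<0$. Take $0<b<-2s$ and $R=N^{1/b}$. With $q=F'$ and $t_0$ as in Proposition~\ref{P:sol}, put
\[
q_N(t,x)=R^{1/2}q(R^2t-t_0,Rx),\qquad t_N=t_0/R^2.
\]
Since $b<1$, we have $t_N\to0$ and $N/R\to0$. By \eqref{sol1}, $\|q_N(0)\|_{H^s}^2\lesssim NR^{2s}\to0$. Moreover,
\[
Q_N(t_N,x)=R^{-1/2}\bigl[F(0,Rx)-F(-t_0,0)\bigr].
\]
Fix $\varphi\in C_c^\infty$ with $\varphi'=1$ on $[-1,1]$. By \eqref{sol1}--\eqref{sol3},
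\[
\Bigl|\int q_N(t_N)\varphi\,dx\Bigr|\gtrsim R^{2b-\frac32},\qquad\int_{-1}^1|Q_N(t_N)|^p\,dx\gtrsim R^{(p+1)b-1-\frac p2}.
\]
The first quantity diverges if $b>\frac34$, and the second if $b>-2s_p$. Such $b$ are available when $s<-\frac38$ and $s<s_p$, respectively. In those cases no extension is continuous at $(0,0)$.

Finally, for $\sigma\leq0$, testing against $\varphi(Rx/2N)$ gives
\[
\|q_N(t_N)\|_{H^\sigma}\gtrsim NR^{-\frac12}(N/R)^{-\frac12-\sigma}=R^{\frac b2+(1-b)\sigma}.
\]
If $\sigma>\frac s{1+2s}$, this diverges once $b$ is close enough to $-2s$. The case $\sigma>0$ follows a fortiori.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:L2}]
Schwartz solutions conserve the $L^2$ norm, so $\|\Phi(t,q_0)\|_{L^2}\leq\|q_0\|_{L^2}$ for all $q_0\in L^2$. Together with Theorem~\ref{t:p} for $p=1$ and $s=0$, this gives joint sequential continuity in the weak topology. The group law therefore passes from Schwartz data to $L^2$. Applying the norm inequality forward and backward in time shows that it is an equality. Weak convergence together with convergence of norms implies norm convergence, which completes the proof.
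\end{proof}

\begin{thebibliography}{99}

\bibitem{BP} H.~Bahouri and G.~Perelman, \emph{Global well-posedness for the derivative nonlinear Schr\"odinger equation}, Invent. Math. \textbf{229} (2022).

\bibitem{BP2} H.~Bahouri and G.~Perelman, \emph{Global well-posedness for the derivative nonlinear Schr\"odinger equation on the circle}, arXiv:2609.10005.

\bibitem{BB} D.~Bilman and R.~Buckingham, \emph{Large-order asymptotics for multiple-pole solitons of the focusing nonlinear Schr\"odinger equation}, J. Nonlinear Sci. \textbf{29} (2019).

\bibitem{dB} L.~de~Branges, \emph{Hilbert Spaces of Entire Functions}, Prentice-Hall, 1968.

\bibitem{BH} M.~R. Bridson and A.~Haefliger, \emph{Metric Spaces of Non-Positive Curvature}, Springer, 1999.

\bibitem{FGO} K.~Fujiwara, V.~Georgiev, and T.~Ozawa, \emph{Self-similar solutions to the derivative nonlinear Schr\"odinger equation}, J. Differential Equations \textbf{268} (2020).

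\bibitem{GM} O.~Goubet and L.~Molinet, \emph{Global attractor for weakly damped nonlinear Schr\"odinger equations in $L^2(\R)$}, Nonlinear Anal. \textbf{71} (2009).

\bibitem{GLL} B.~Guo, L.~Ling, and Q.~P. Liu, \emph{High-order solutions and generalized Darboux transformations of derivative nonlinear Schr\"odinger equations}, Stud. Appl. Math. \textbf{130} (2013).

\bibitem{HKNV} B.~Harrop-Griffiths, R.~Killip, M.~Ntekoume, and M.~Vi\c{s}an, \emph{Global well-posedness for the derivative nonlinear Schr\"odinger equation in $L^2(\R)$}, arXiv:2204.12548.

\bibitem{HKV} B.~Harrop-Griffiths, R.~Killip, and M.~Vi\c{s}an, \emph{Large-data equicontinuity for the derivative NLS}, Int. Math. Res. Not. (2023).

\bibitem{HO} N.~Hayashi and T.~Ozawa, \emph{On the derivative nonlinear Schr\"odinger equation}, Phys. D \textbf{55} (1992).

\bibitem{JLPS} R.~Jenkins, J.~Liu, P.~Perry, and C.~Sulem, \emph{Global existence for the derivative nonlinear Schr\"odinger equation with arbitrary spectral singularities}, Anal. PDE \textbf{13} (2020).

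\bibitem{KN} D.~J. Kaup and A.~C. Newell, \emph{An exact solution for a derivative nonlinear Schr\"odinger equation}, J. Math. Phys. \textbf{19} (1978).

\bibitem{KNV} R.~Killip, M.~Ntekoume, and M.~Vi\c{s}an, \emph{On the well-posedness problem for the derivative nonlinear Schr\"odinger equation}, Anal. PDE \textbf{16} (2023).

\bibitem{KVZ} R.~Killip, M.~Vi\c{s}an, and X.~Zhang, \emph{Low regularity conservation laws for integrable PDE}, Geom. Funct. Anal. \textbf{28} (2018).

\bibitem{KT} H.~Koch and D.~Tataru, \emph{Conserved energies for the cubic nonlinear Schr\"odinger equation in one dimension}, Duke Math. J. \textbf{167} (2018).

\bibitem{Lev} B.~Ya. Levin, \emph{Lectures on Entire Functions}, Amer. Math. Soc., 1996.

\bibitem{Maj} M.~Majdoub, \emph{Uniform local smoothing for the derivative NLS and the soliton mass threshold}, arXiv:2611.05330.

\bibitem{Str} R.~S. Strichartz, \emph{Multipliers on fractional Sobolev spaces}, J. Math. Mech. \textbf{16} (1967).

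\bibitem{Tak} H.~Takaoka, \emph{Well-posedness for the one-dimensional nonlinear Schr\"odinger equation with the derivative nonlinearity}, Adv. Differential Equations \textbf{4} (1999).

\bibitem{WZ} Y.~Wang and Y.~Zine, \emph{Norm inflation for the derivative nonlinear Schr\"odinger equation}, arXiv:2206.08719.

\end{thebibliography}

\end{document}
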